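\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Dehn twists and connectivity of $\partial FF_n$]{Dehn Twists and Connectivity of the Boundary of the Free Factor Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bestvina, Chaika and Hensel that the
free factor complex has path connected and locally path connected Gromov
boundary. The proof lowers the required rank from $18$ to $4$ and also gives
linear connectivity.
\end{abstract}
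\maketitle

\section{Introduction}

Much of the large-scale geometry of a hyperbolic space is recorded in its
boundary at infinity, and one of the first things to ask about a boundary is
whether it is connected. For the curve graph of a non-exceptional surface,
Gabai \cite{Gab} proved that the boundary is path connected and locally path
connected.

For $\Out(F_n)$, the part of the curve graph is often played by the \emph{free
factor complex} $FF_n$. Its vertices are the conjugacy classes of nontrivial
proper free factors of $F_n$, and its simplices are chains under inclusion.
Bestvina and Feighn \cite{BF} proved that it is hyperbolic. Bestvina, Chaika and
Hensel \cite{BCH} proved the analogue of Gabai's theorem for $n\geq 18$. The
purpose of this article is to give a simpler proof of their result, in the
following stronger form.

\begin{thm}\label{thm:main}
Let $n\geq 4$. Then $\partial FF_n$ is path connected and locally path
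connected. Moreover it is linearly connected: for any visual metric $\varrho$
there is $\kappa$ so that any two points $\xi,\eta$ are joined by a path of
diameter at most $\kappa\,\varrho(\xi,\eta)$.
\end{thm}

For $n\geq4$ this answers the first question in \cite[Section 1.3]{BCH} and
\cite[Question 1.8]{Wri}. As in \cite{BCH}, there is a consequence for the
complex itself.

\begin{cor}\label{cor:ends}
If $n\geq 4$, then $FF_n$ has one end.
\end{cor}

\subsection{Outline of proof}
We find paths in the limit set of a finitely generated semigroup.

Let $G$ be the kernel of the action of $\Out(F_n)$ on $H_1(F_n;\Z/p)$, for a
suitable prime $p$, and let $S$ be a finite generating set of $G$. Make
$\Out(F_n)$ into a graph by joining $g$ to $gs$ for $s\in S$. Right
multiplication by each of the following finite sets takes connected sets to
connected sets.
\begin{itemize}
\item A set $T_N$ of products of two commuting Dehn twists, with larger
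exponent $N$. This works because $S$ can be chosen so that each generator
commutes with one of the twists.
\item A large ball $B$ in any coset $\phi G$. This works because $G$ is normal.
\end{itemize}
All elements of $B$ act in the same way on homology mod $p$. By making this
action generic, we put the twists in general position with respect to all their
$B$-conjugates at once. A ping-pong argument with cyclic words then shows that
products of elements of $W=BT_N$ move along uniform quasigeodesics in $FF_n$,
if $N$ is large. Since $W,W^2,W^3,\dots$ are connected, their limit set
$K\subset\partial FF_n$ is path connected, and so is $K\cup sK$ for $s\in S$.

To join two arbitrary boundary points, we follow a quasigeodesic between them by
an edge path in $G$. To each vertex of this path we attach translates of $K$,
twisted so that they face away from the basepoint. These translates link up to
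give the required path.

Section~\ref{sec:prelim} lists the results we quote. Apart from hyperbolicity of
$FF_n$ they are classical: Whitehead's lemma, bounded cancellation, the finite
generation theorems of Nielsen, Magnus and McCool, and generators for congruence
subgroups of $\SL_n(\Z)$. Section~\ref{sec:twists} constructs $T_N$ and $B$,
Section~\ref{sec:progress} contains the ping-pong argument, and
Section~\ref{sec:proof} proves the theorem and the corollary.

\subsection{Previous work}
The proof in \cite{BCH} uses the description of $\partial FF_n$ by arational
trees \cite{BR,Ham}. It starts with paths in copies of $\mathcal{PML}$, obtained
from \cite{CH,LS}, and removes non-arational trees from them by means of explicit
relations in $\Out(F_n)$. These are checked case by case, with nonorientable
surfaces in odd rank. The present proof uses no surfaces, $\R$-trees, currents or
folding paths. It does keep two ideas from \cite{BCH}: paths are limits of
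successive refinements, and one crosses a generator using a high power of an
element that commutes with it.

Wright \cite{Wri} proved linear connectivity for boundaries of curve graphs by
pushing paths away from a basepoint inside the graph, in the spirit of
Bestvina--Mess \cite{BM}; see \cite{LT,Mu} for other spaces. We also work inside
the graph. Wright's tools are the bounded geodesic image theorem and induction on
complexity, and we need neither.

Several other ingredients have precedents. Moving a set of generators with many
commutation relations into generic position is a device of Ershov--He \cite{EH}
and Church--Ershov--Putman \cite{CEP}; the use of Zariski density for this comes
from \cite{CEP}. Our use of a finitely generated normal subgroup was suggested by
point pushing in \cite{LS}. Ping-pong for Dehn twists of free groups appears in
\cite{CP,Gul}. Bounding distance by nested sets follows Masur--Minsky \cite{MM},
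and Whitehead's lemma is applied to powers of a filling word in a similar way in
\cite{BBW}. The proof of Proposition~\ref{prop:K} is the usual argument for
connectedness of self-similar sets \cite{Hata}.

\subsection{Questions}
Two questions from \cite{BCH} seem especially natural from this point of view.
\begin{enumerate}
\item Is $\partial FF_3$ connected? We twist along words that fill free factors
of corank two. In rank $3$ such factors are cyclic, and the proof of
Lemma~\ref{lem:fill} breaks down.
\item Is $\partial FF_n$ highly connected for large $n$? One could try to replace
our pairs of commuting twists by larger commuting families.
\end{enumerate}

\section{$\Out(F_n)$ preliminaries}\label{sec:prelim}

Fix $n\geq4$ and a basis $x_1,\dots,x_n$ of $F_n$. We write $[t]\in\Z^n$ for the
homology class of an element or conjugacy class $t$. We often use the consequence
of Kurosh's theorem that a free factor of $F_n$ meets any subgroup $H$ in a free
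factor of $H$.

\subsection{The free factor complex}
Let $X$ be the graph whose vertices are the conjugacy classes of primitive
elements, two being adjacent if they have representatives in a common proper free
factor. The map $t\mapsto\langle t\rangle$ is a quasi-isometry $X\to FF_n$; a
coarse inverse picks a primitive element in each factor. So $X$ is hyperbolic by
\cite{BF}. The induced map of boundaries is quasisymmetric \cite{BS}, and hence
preserves linear connectivity. We therefore work with $X$. The group $\Out(F_n)$
acts transitively on its vertices, and our basepoint $o$ is the class of $x_1$.

We use the following standard facts about the Gromov product on
$X\cup\partial X$. They do not need local compactness; see \cite{Vai}. Here
$\delta$ depends only on $X$.
\begin{enumerate}
\item[(H1)] $(\xi|\zeta)_o\geq\min\{(\xi|\eta)_o,(\eta|\zeta)_o\}-\delta$. Moving
the basepoint a distance $r$ changes Gromov products by at most $r$.
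\item[(H2)] $(y|\zeta)_o\leq d(o,y)\leq (y|\zeta)_o+(o|\zeta)_y+\delta$ for
$y\in X$.
\item[(H3)] Quasigeodesic rays converge, and distinct boundary points are joined
by a quasigeodesic with constants depending only on $X$. If $y$ lies on a
quasigeodesic with ends $\xi,\eta\in X\cup\partial X$, then $(\xi|\eta)_y\leq C$
and $(y|\xi)_o\geq(\xi|\eta)_o-C$, where $C$ depends only on $X$ and the
quasigeodesic constants.
\end{enumerate}
A visual metric on $\partial X$ is one that agrees with
$e^{-\epsilon(\xi|\eta)_o}$ up to a bounded factor, for some $\epsilon>0$.

\begin{lem}\label{lem:lift}
Let $G<\Out(F_n)$ have finite index, and fix a finite generating set of $G$. For
each integer $R\geq1$ there is $R'$ with the following property. Any $g,g'\in G$
with $d(go,g'o)\leq R$ are joined by a path in the Cayley graph of $G$ whose
vertices $h$ all satisfy $d(go,ho)\leq R'$.
\end{lem}

\begin{proof}
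The stabilizer $\Sigma$ of $o$ in $\Out(F_n)$ is finitely generated by McCool
\cite{McC}. Put $A_0=\langle x_1,\dots,x_{n-1}\rangle$, and let $\Delta$ be the
image in $\Out(F_n)$ of $\mathrm{Aut}(A_0)$, acting trivially on $x_n$. It is
finitely generated by Nielsen's theorem, and its elements move $o$ by at most
$1$.

Suppose $d(o,fo)\leq1$. Some free factor $A$ of rank $n-1$ contains $x_1$ and a
representative of $fo$, and both are primitive in $A$. So some $\sigma\in\Sigma$
takes $A_0$ to $A$, and then $\sigma^{-1}fo\in\Delta o$. Thus
$f\in\Sigma\Delta\Sigma$.

We may assume $g=1$, so that $g'\in(\Sigma\Delta\Sigma)^R$. Spell out each factor
in fixed generators of $\Sigma$ or $\Delta$. The prefixes $1=f_0,\dots,f_m=g'$ of
the resulting word satisfy $d(o,f_ko)\leq R$. Write $f_k=h_kr_k$ with $h_k\in G$
and $r_k$ in a fixed finite transversal containing $1$. Then $h_0=1$, $h_m=g'$,
the distances $d(h_ko,f_ko)$ are bounded, and the elements $h_k^{-1}h_{k+1}$ lie
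in a fixed finite set. Join consecutive $h_k$ by geodesics in the Cayley graph.
\end{proof}

\subsection{Words and Whitehead graphs}
A nontrivial conjugacy class $t$ determines a bi-infinite periodic reduced word
$t^\infty$. We say that $t$ \emph{contains} a word $w$ if $w$ or $w^{-1}$ is a
subword of $t^\infty$. We write $|t|$ for the cyclically reduced length.

\begin{lem}\label{lem:bcc}
Let $c\neq1$ be cyclically reduced, let $\theta\in\Out(F_n)$, and let $L>0$. The
following holds for all sufficiently large $M$. If $t$ contains $c^M$, then
$\theta(t)$ contains every word of length at most $L$ that $\theta(c)$ contains.
\end{lem}

\begin{proof}
Fix an automorphism representing $\theta$. It sends $c^M$ to a reduced word
$\gamma c_0^M\gamma^{-1}$, where $c_0$ is cyclically reduced and $\gamma,c_0$ do
not depend on $M$. By bounded cancellation \cite{Coo}, only a bounded number of
letters at each end of this word are lost when the image of $t^\infty$ is
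reduced.
\end{proof}

A set of conjugacy classes is \emph{separable} if there is a nontrivial
decomposition $F_n=A*A'$ so that each member has a representative in $A$ or in
$A'$. The \emph{Whitehead graph} of the set has vertices $x_i^{\pm1}$, and an edge
from $x^{-1}$ to $y$ whenever some member contains the two-letter word $xy$. A
graph is \emph{$2$-connected} if it is connected and has no cut vertex. Adding
edges preserves this property.

\begin{thm}[Whitehead \cite{Whi}, Stallings \cite{Sta}]\label{thm:wh}
In a free group of finite rank at least $2$, a finite set of nontrivial conjugacy
classes is non-separable if and only if its image under some automorphism has a
$2$-connected Whitehead graph.
\end{thm}

\subsection{Congruence subgroups}
When we describe an automorphism, basis elements that are not mentioned are
fixed. Let $\Gamma(m)$ be the kernel of $\SL_n(\Z)\to\SL_n(\Z/m)$, and let
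$E_{kl}$ be the matrix units.

\begin{thm}[Magnus \cite{Mag}]\label{thm:magnus}
The kernel of the surjection $\Out(F_n)\to\GL_n(\Z)$ is generated by the maps
$x_k\mapsto x_lx_kx_l^{-1}$ and $x_k\mapsto x_k[x_l,x_m]$, with $k,l,m$ distinct.
\end{thm}

\begin{thm}[\cite{BLS,Men,Tits}]\label{thm:tits}
For $n\geq3$ and $m\geq2$, the group generated by the matrices $I+mE_{kl}$,
$k\neq l$, contains $\Gamma(m^2)$.
\end{thm}

Indeed, $\Gamma(m^2)$ is the normal closure in $\SL_n(\Z)$ of the matrices
$I+m^2E_{kl}$ by Bass--Lazard--Serre and Mennicke, and Tits showed that this
normal closure lies in the stated group. See also \cite{Nica}.

\section{Basic twists and connected sets}\label{sec:twists}

\subsection{Twistors and a generic matrix}
For $i\neq j$ put
\[
A_{ij}=\langle x_k: k\neq i,j\rangle,\qquad
u_{ij}=\prod_{k\neq i,j}x_k^2,\qquad v_{ij}=\prod_{k\neq i,j}x_k^3,
\]
with the products in increasing order of $k$. We call the words $u_{ij},v_{ij}$
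\emph{twistors}. The Whitehead graph of $u_{ij}$ or $v_{ij}$ in $A_{ij}$ is a
cycle through all the vertices. By Theorem~\ref{thm:wh}, neither word lies in a
proper free factor of $A_{ij}$. Hence a free factor of $F_n$ containing one of
them contains $A_{ij}$.

Once a prime $p$ is given, call a vector in $\Z^n$ or $(\Z/p)^n$ \emph{full} if
none of its coordinates is $0$ mod $p$.

\begin{lem}\label{lem:generic}
There are $\Phi\in\SL_n(\Z)$ and a prime $p\geq5$ so that:
\begin{enumerate}
\item[(G1)] $\Phi[c]$ and $\Phi^{-1}[c]$ are full for every twistor $c$;
\item[(G2)] no $2\times2$ minor of $\Phi$ is $0$ or $\pm1$ mod $p$;
\item[(G3)] for each nonzero $a\in(\Z/p)^n$, one of $a,\Phi a,\dots,\Phi^{n-1}a$
is full.
\end{enumerate}
\end{lem}

\begin{proof}
The three conditions hold if the following finitely many integer polynomials in
the entries of $\Phi$ are nonzero mod $p$:
\begin{itemize}
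\item the coordinates of $\Phi^{\pm1}[c]$;
\item $\mu^3-\mu$, for each $2\times 2$ minor $\mu$;
\item for each $(i_0,\dots,i_{n-1})\in\{1,\dots,n\}^n$, the determinant of the
matrix whose $j$-th row is row $i_j$ of $\Phi^j$, for $0\leq j<n$.
\end{itemize}
None of them vanishes identically on $\SL_n(\R)$. This is clear for the first two
kinds. For the third, take $\Phi=V\mathrm{diag}(d_1,\dots,d_n)V^{-1}$, where $V$
has no zero entry. The determinant is then
$\det(V_{i_jk}\,d_k^{\,j})_{j,k}/\det V$. This is a homogeneous polynomial in the
$d_k$, and it is nonzero because its $n!$ terms are multiples of distinct
monomials. So it is nonzero for some positive $d_k$ with product $1$.

Since $\SL_n$ is irreducible and $\SL_n(\Z)$ is Zariski dense in it, all the
polynomials take nonzero values at some $\Phi\in\SL_n(\Z)$. Let $p\geq 5$ be a
prime dividing none of these values.
\end{proof}

Fix $\Phi$, $p$, and a lift $\phi\in\Out(F_n)$ of $\Phi$. From now on
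\[ G=\ker\bigl(\Out(F_n)\to\GL_n(\Z/p)\bigr). \]

\subsection{Basic twists}
The \emph{basic twists} are the following elements of $G$:
\[ \rho_{ij}\colon x_i\mapsto x_iu_{ij}^{\,p},\qquad
   \lambda_{ij}\colon x_i\mapsto v_{ij}^{\,p}x_i\qquad(i\neq j). \]
We call the pairs $(\rho_{ij},\lambda_{ik})$ and $(\rho_{ij},\lambda_{ji})$
\emph{compatible}, where $j=k$ is allowed. In a compatible pair neither twistor
involves a letter moved by either twist, so the two twists commute. Any two basic
twists are joined by a chain of compatible pairs: the first kind of pair connects
all twists moving $x_i$, and the second kind changes $i$.

A \emph{multitwist} is an element given in the form $\tau=\rho^q\lambda^r$, where
$(\rho,\lambda)$ is compatible and $q,r\in\Z$. Its \emph{size} is
$\max\{|q|,|r|\}$. A multitwist fixes some basis element, so
\begin{equation}\label{eq:two}
d(o,\tau o)\leq2 .
\end{equation}

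\begin{lem}\label{lem:gens}
The group $G$ has a finite symmetric generating set $S$, containing the basic
twists, so that each $s\in S$ commutes with some basic twist.
\end{lem}

\begin{proof}
Take the basic twists, the following elements of $G$ (with $k,l,m$ distinct), and
all their inverses.
\begin{enumerate}
\item $x_k\mapsto x_k[x_l,x_m]$ and $x_k\mapsto x_kx_l^p$. These commute with
$\lambda_{kl}$.
\item $x_k\mapsto x_lx_kx_l^{-1}$. This commutes with $\rho_{ik}$ for
$i\neq k,l$.
\item $x_k\mapsto x_kz^{-p}$, $x_{k+1}\mapsto z^px_{k+1}$, where $k<n$ and
$z=x_kx_{k+1}$. This automorphism fixes $z$ and $x_k^2x_{k+1}^2=x_kzx_{k+1}$. If
$i\neq j$ lie outside $\{k,k+1\}$, it therefore fixes $u_{ij}$ and commutes with
$\rho_{ij}$.
\end{enumerate}
By Theorem~\ref{thm:magnus}, it is enough to show that the images of these
elements generate the image of $G$ in $\GL_n(\Z)$, which is $\Gamma(p)$. By
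Theorem~\ref{thm:tits}, the group they generate contains $\Gamma(p^2)$. The map
$I+pY\mapsto Y$ embeds $\Gamma(p)/\Gamma(p^2)$ in the additive group of trace zero
matrices over $\Z/p$. Type (1) gives all off-diagonal matrix units, and type (3)
gives matrices with diagonal part $E_{k+1,k+1}-E_{kk}$. Together these span the
trace zero matrices.
\end{proof}

\subsection{Connected sets}
Call $g,g'\in\Out(F_n)$ \emph{adjacent} if $g^{-1}g'\in S$. A subset of
$\Out(F_n)$ is \emph{connected} if it spans a connected subgraph. Left
multiplication preserves adjacency.

For $N\geq1$, let $T_N$ be the finite set of multitwists $\rho^q\lambda^r$ of size
$N$ with $q,r\geq0$. Since $G$ is normal, some ball $U$ about $1$ in the Cayley
graph of $G$ contains $\phi^{-1}S\phi$. Put $B=\phi U$. This set is finite, and
all its elements act on $(\Z/p)^n$ as $\Phi$.

\begin{lem}\label{lem:connected}
If $Z\subset\Out(F_n)$ is connected, then so are $ZB$ and $ZT_N$. Also,
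$T_N\cup T_{N+1}$ is connected.
\end{lem}

\begin{proof}
For the first claim it suffices to show that $Y$ and $Y\cup sY$ are connected when
$Y\in\{B,T_N\}$ and $s\in S$.

The set $B$ is connected, and $s\phi=\phi(\phi^{-1}s\phi)$ lies in $B\cap sB$.

The elements of $T_N$ coming from one compatible pair $(\rho,\lambda)$ form a path
from $\rho^N$ through $\rho^N\lambda^N$ to $\lambda^N$. Following chains of
compatible pairs shows that $T_N$ is connected. If $D$ is a basic twist commuting
with $s$, then $sD^N=D^Ns$ is adjacent to $D^N$. So $T_N\cup sT_N$ is connected.

Finally, $D^N$ is adjacent to $D^{N+1}$.
\end{proof}

\section{Making progress}\label{sec:progress}

In this section we show that products which alternate between multitwists of large
size and elements of $B$ make linear progress in $X$. We keep track of whether a
conjugacy class contains a high power of a twistor.

\subsection{Runs}

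\begin{lem}\label{lem:fill}
If $c,c'$ are twistors and $b\in B$, then $\{c,b(c')\}$ is non-separable.
\end{lem}

\begin{proof}
Let $A_{ij}$ and $A_{kl}$ be the factors belonging to $c$ and $c'$. Suppose a
decomposition $F_n=A*A'$ shows that the pair is separable. Then each of $A_{ij}$
and $b(A_{kl})$ is conjugate into $A$ or into $A'$. The map
\[ H_1(A_{kl})\xrightarrow{\ b\ }\Z^n\longrightarrow\Z^n/H_1(A_{ij})=\Z^2 \]
is given mod $p$ by a $2\times(n-2)$ submatrix of $\Phi$, so it has rank $2$ by
(G2). Thus $H_1(A_{ij})+bH_1(A_{kl})$ has rank $n$, and the two subgroups cannot be
conjugate into the same factor. Comparing ranks gives $2(n-2)\leq n$. So $n=4$, and
the two subgroups are conjugate to $A$ and $A'$ in some order. But then the
displayed map is an isomorphism and has determinant $\pm1$, contrary to (G2).
\end{proof}

An \emph{$M$-run} is a word $c^{\pm M}$, where $c$ is a twistor.

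\begin{lem}\label{lem:twist}
Let $t$ be a conjugacy class with $[t]$ full, and let $\tau$ be a multitwist of
size at least $M\geq1$. Then $t$ contains a word $\omega$ of length at most
$|t|+1$ so that one of the following holds:
\begin{enumerate}
\item $\omega$ has an $M$-run as a subword;
\item $\tau(t')$ contains an $M$-run for every class $t'$ containing $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\tau=\rho^q\lambda^r$ with $\rho\colon x\mapsto xu^p$ and
$\lambda\colon y\mapsto v^py$. Here $x,y$ are basis elements, possibly equal, that
do not occur in the twistors $u,v$. Assume $|q|\geq M$. The case $|r|\geq M$ is the
same, with words read from right to left and the roles of $(x,u)$ and $(y,v)$
exchanged.

Call $x^{\pm1},y^{\pm1}$ \emph{markers}. In a reduced word, call the possibly empty
subword between two consecutive markers a \emph{syllable}. The map $\tau$ inserts
$u^{pq}$ after each $x$, $u^{-pq}$ before each $x^{-1}$, $v^{pr}$ before each $y$,
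and $v^{-pr}$ after each $y^{-1}$. A syllable between mutually inverse markers is
nontrivial and is replaced by a conjugate of itself. So no markers cancel, and the
image word can be reduced one syllable at a time.

Since $[t]$ is full, after inverting $t$ we may assume that the exponent sum of $x$
in $t$ is positive. Then for some occurrence of $x$ in $t^\infty$ the next marker
$z$ is not $x^{-1}$. Let $\omega=xwz$ be the corresponding subword. It has length at
most $|t|+1$. If $t'$ contains $\omega$, then $\tau(t')$ contains the reduced form
$w'$ of $u^{pq}wv^m$, where $m=pr$ if $z=y$ and $m=0$ otherwise.

Now $u^{pq}=w'v^{-m}w^{-1}$. So the reduced word $u^{pq}$ is a concatenation of a
subword of $w'$, a subword of $v^{-m}$, and a subword of $w^{-1}$. The middle piece
has length at most $4\leq|u|$. Indeed, any five consecutive letters of $u^{pq}$
include two equal letters with a different letter on each side, and this pattern
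does not occur in a power of $v$. Since $p\geq5$, one of the other two pieces has
length at least
\[ \tfrac12(5M-1)|u|\geq(M+1)|u|. \]
Hence $u^{M}$ or $u^{-M}$ is a subword of $w$ or of $w'$, giving (1) or (2).
\end{proof}

\begin{prop}\label{prop:runs}
There is $M\geq 1$ so that the set $\cR$ of vertices of $X$ containing an $M$-run
has the following properties, for all $b\in B\cup B^{-1}$ and all multitwists
$\tau$ of size at least $M$.
\begin{enumerate}
\item[(R1)] Every vertex $t$ with $[t]$ full lies in $\cR\cup\tau\cR$.
\item[(R2)] $\tau b\cR\subset\cR$.
\item[(R3)] No vertex of $\cR$ is equal or adjacent to a vertex of $b\cR$.
\end{enumerate}
\end{prop}

\begin{proof}
We show that each property holds for all sufficiently large $M$. Note that there
are only finitely many twistors and finitely many $b$.

(R1) Apply Lemma~\ref{lem:twist} to $t$ and $\tau^{-1}$, with $t'=t$.

(R2) Let $L$ be the maximum of $|b(c)|+1$ over all $b$ and all twistors $c$. Take
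$M>L$ large enough that Lemma~\ref{lem:bcc} applies to each $c$, $b$ and this $L$.
Suppose $t$ contains $c^M$. By (G1) the vector $[b(c)]$ is full, so we may apply
Lemma~\ref{lem:twist} to $b(c)$ and $\tau$. The resulting word $\omega$ has length
at most $L$. It is therefore contained in $b(t)$, and it is too short for
alternative (1). So $\tau b(t)$ contains an $M$-run.

(R3) The statements for $b$ and $b^{-1}$ are equivalent, so let $b\in B$. For each
pair of twistors $c,c'$, Lemma~\ref{lem:fill} and Theorem~\ref{thm:wh} give $\theta$
so that $\{\theta(c),\theta b(c')\}$ has a $2$-connected Whitehead graph. Suppose
$t$ contains $c^M$ and $t'$ contains $(c')^M$. If $M$ is large enough,
Lemma~\ref{lem:bcc} with $L=2$ shows that every edge of this graph is an edge of the
Whitehead graph of $\{\theta(t),\theta b(t')\}$. So $\{t,b(t')\}$ is non-separable,
and $d(t,bt')\geq2$.
\end{proof}

Fix this $M$, and call a multitwist \emph{large} if it has size at least $M$.
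Observe that $o\notin\cR$, since each twistor involves at least two letters.

\subsection{The distance estimate}

\begin{prop}\label{prop:progress}
Let $\tau_1,\dots,\tau_k$ be large multitwists. Let $b_1,\dots,b_{k-1}$ be a
sequence of elements of $B^{-1}$ followed by a sequence of elements of $B$, where
either sequence may be empty. Then
\[ d(o,\tau_1b_1\tau_2\cdots b_{k-1}\tau_k\,o)>\frac{k}{2n}-1. \]
\end{prop}

\begin{proof}
Put $h_1=1$ and $h_{j+1}=h_j\tau_jb_j$. For $1\leq j\leq k$ define
\[ P_j=h_j\cR,\qquad Q_j=h_j\tau_j\cR . \]
Applying (R2) to $\tau_jb_j$ and to $\tau_{j+1}^{-1}b_j^{-1}$ gives
\[ P_1\supset P_2\supset\cdots\supset P_k,\qquad
   Q_1\subset Q_2\subset\cdots\subset Q_k . \]
By (R3), no vertex of $Q_j$ is adjacent to a vertex of $P_{j+1}$. We claim that
\begin{equation}\label{eq:cover}
\text{every vertex lies in }P_{j+1}\cup Q_{j+2n}\qquad(0\leq j\leq k-2n).
\end{equation}
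Given a vertex $t$, consider the $2n$ vectors $[h_i^{-1}t]$ mod $p$, for
$j<i\leq j+2n$. They are nonzero since $t$ is primitive. Multitwists act trivially
mod $p$, so each vector is obtained from the previous one by $\Phi^{\pm1}$, and the
sign changes at most once. Thus either the first $n$ or the last $n$ vectors are
$a,\Phi a,\dots,\Phi^{n-1}a$ in some order, for some $a\neq0$. By (G3) some
$[h_i^{-1}t]$ is full, and by (R1) we get
$t\in P_i\cup Q_i\subset P_{j+1}\cup Q_{j+2n}$. This proves \eqref{eq:cover}.

Let $o=t_0,\dots,t_\ell=h_k\tau_ko$ be an edge path, and suppose
$2n(\ell+1)\leq k$. We have $t_0\notin P_1$. If $t_i\notin P_{2ni+1}$, then
$t_i\in Q_{2n(i+1)}$ by \eqref{eq:cover}, and hence $t_{i+1}\notin P_{2n(i+1)+1}$
when $i<\ell$. By induction $t_\ell\in Q_{2n(\ell+1)}\subset Q_k$. This says that
$o\in\cR$, which is false.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

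In this section \emph{uniform} means depending only on $n$ and the choices made so
far. The letter $C$ denotes a uniform constant, which may change from line to line.

Let $W$ be the finite set $BT_M$. A \emph{ray from $g_0$} is a sequence
$(g_k)_{k\geq0}$ in $\Out(F_n)$ with $g_{k+1}\in g_kW$. Along a ray the distances
$d(g_ko,g_{k+1}o)$ are uniformly bounded, and Proposition~\ref{prop:progress} gives
\[ d(g_ko,g_lo)\geq\frac{|k-l|}{2n}-1-\max_{b\in B}d(o,bo). \]
So $(g_ko)$ is a uniform quasigeodesic. We call its endpoint in $\partial X$ the
\emph{limit} of the ray. Let $K\neq\emptyset$ be the set of limits of rays from $1$.
Then $gK$ is the set of limits of rays from $g$.

\begin{prop}\label{prop:K}
If $Z\subset\Out(F_n)$ is connected, then $ZK$ is path connected.
\end{prop}

\begin{proof}
It is enough to treat $Z=\{1,s\}$ with $s\in S$, so all rays in this proof start at
$1$ or $s$. If $(g_k)$ is such a ray with limit $\zeta$, then
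$(g_ko|\zeta)_o\geq k/(2n)-C$ by (H2) and (H3). It follows from (H1) that if two
rays have equal or adjacent $k$-th terms, their limits satisfy
\begin{equation}\label{eq:close}
(\zeta|\zeta')_o\geq \frac{k}{2n}-C .
\end{equation}

Let $(g_k)$ and $(g'_k)$ be any two rays. We construct functions
$f_k\colon[0,1]\to\Out(F_n)$ so that:
\begin{enumerate}
\item[(a)] $[0,1]$ is partitioned into finitely many intervals of positive length on
which $f_k$ is constant, with equal or adjacent values on consecutive intervals;
\item[(b)] $f_k(0)=g_k$, $f_k(1)=g_k'$, and $f_{k+1}(x)\in f_k(x)W$ for all $x$.
\end{enumerate}
Let $f_0$ be $g_0$ on $[0,\frac12)$ and $g'_0$ on $[\frac12,1]$. Suppose $f_k$ takes
the values $h_1,\dots,h_m$ on its consecutive intervals $I_1,\dots,I_m$. By
Lemma~\ref{lem:connected}, the sets $h_iW$ and $h_iW\cup h_{i+1}W$ are connected. So
for $i<m$ there are equal or adjacent elements $e_i^+\in h_iW$ and
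$e_{i+1}^-\in h_{i+1}W$. Put $e_1^-=g_{k+1}$ and $e_m^+=g'_{k+1}$. Subdivide $I_i$,
and let $f_{k+1}$ run on it through the vertices of a path in $h_iW$ from $e_i^-$ to
$e_i^+$. This completes the induction.

For each $x$ the sequence $(f_k(x))_k$ is a ray. Let $f(x)$ be its limit. If
$|x-x'|$ is less than the length of the shortest interval of $f_k$, then $f_k(x)$
and $f_k(x')$ are equal or adjacent. So $f$ is continuous by \eqref{eq:close}. It is
a path in $K\cup sK$ joining the limits of the two given rays.
\end{proof}

Next we show that, after enough twisting, $K$ faces away from any given vertex.

\begin{lem}\label{lem:away}
There is a uniform $C_0$ with the following property. For every vertex $y$, and all
$N$ sufficiently large in terms of $y$, we have $(y|\zeta)_o\leq C_0$ for all
$\zeta\in T_NK$.
\end{lem}

\begin{proof}
Let $\zeta,\zeta'\in K$ be the limits of rays $(g_k),(g'_k)$ from $1$, and let $\tau$
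be a large multitwist. The element $g_k^{-1}\tau g'_l$ is a product of the form in
Proposition~\ref{prop:progress}, with $k+l+1$ multitwists. Together with
\eqref{eq:two}, this shows that
\[ \dots,\ g_2o,\ g_1o,\ o,\ \tau o,\ \tau g_1'o,\ \tau g_2'o,\ \dots \]
is a uniform quasigeodesic. By (H3) there is a uniform $C_1$ with
\begin{equation}\label{eq:turn}
(\zeta|\tau\zeta')_o\leq C_1\qquad\text{for all }\zeta,\zeta'\in K
\text{ and all large }\tau .
\end{equation}

Put $C_0=C_1+\delta+2$. Call a multitwist $\tau$ \emph{bad} if $(y|\tau\zeta)_o>C_0$
for some $\zeta\in K$. Suppose $\tau=\rho^q\lambda^r$ and
$\tau'=\rho^{q'}\lambda^{r'}$ come from the same compatible pair and are both bad,
with witnesses $\zeta,\zeta'$. By (H1) and \eqref{eq:two},
\[ (\zeta|\tau^{-1}\tau'\zeta')_o=(\tau\zeta|\tau'\zeta')_{\tau o}
   \geq(\tau\zeta|\tau'\zeta')_o-2>C_1 . \]
By \eqref{eq:turn} we get $|q-q'|<M$ and $|r-r'|<M$. So each of the finitely many
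compatible pairs has only finitely many bad pairs of exponents, and $T_N$ has no bad
element once $N$ is large.
\end{proof}

\begin{prop}\label{prop:shadow}
There are nonempty sets $\Omega(g)\subset\partial X$, for $g\in G$, so that:
\begin{enumerate}
\item $\Omega(g)\cup\Omega(g')$ is path connected whenever $g,g'$ are adjacent;
\item $(\zeta|\alpha)_o\geq(go|\alpha)_o-C$ for all $\zeta\in\Omega(g)$ and
$\alpha\in X\cup\partial X$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N(g)$ be the threshold in Lemma~\ref{lem:away} for $y=g^{-1}o$, and put
\[ Z(g)=\bigcup_{N\geq N(g)}gT_N,\qquad\Omega(g)=Z(g)K . \]
By Lemma~\ref{lem:connected} each $Z(g)$ is connected. If $g,g'$ are adjacent, then
$Z(g)\cup Z(g')$ is connected too, since it contains the connected set $\{g,g'\}T_N$
for large $N$. So (1) follows from Proposition~\ref{prop:K}.

If $\zeta\in\Omega(g)$, then $(o|\zeta)_{go}=(g^{-1}o|g^{-1}\zeta)_o\leq C_0$. By
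(H2),
\[ (go|\zeta)_o\geq d(o,go)-C_0-\delta\geq(go|\alpha)_o-C_0-\delta . \]
Now (2) follows from (H1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\xi\neq\eta$ be points of $\partial X$, and join them by a bi-infinite sequence
of vertices forming a uniform quasigeodesic. Since $G$ has finite index, each of
these vertices is uniformly close to a point of $Go$. Lemma~\ref{lem:lift} then gives
an edge path $(g_m)_{m\in\Z}$ in the Cayley graph of $G$ so that the points $g_mo$
stay uniformly close to the quasigeodesic, converge to $\xi$ as $m\to-\infty$, and
converge to $\eta$ as $m\to+\infty$.

Choose $\zeta_m\in\Omega(g_m)$. By Proposition~\ref{prop:shadow}(1) there is a
continuous map $\gamma\colon\R\to\partial X$ with $\gamma(m)=\zeta_m$ and
$\gamma([m,m+1])\subset\Omega(g_m)\cup\Omega(g_{m+1})$. Part (2) of that proposition,
with $\alpha=\xi$ and with $\alpha=\eta$, shows that $\gamma(x)\to\xi$ as
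$x\to-\infty$ and $\gamma(x)\to\eta$ as $x\to+\infty$. So $\gamma$ extends to a path
from $\xi$ to $\eta$.

By (H3) we have $(g_mo|\xi)_o\geq(\xi|\eta)_o-C$ for all $m$. Using part (2) again,
\[ (\gamma(x)|\xi)_o\geq(\xi|\eta)_o-C\qquad\text{for all }x . \]
Hence in a visual metric $\varrho$ the path has diameter at most a fixed multiple of
$\varrho(\xi,\eta)$. This proves path connectivity and linear connectivity. Linear
connectivity implies that path components of open sets are open, which is local path
connectivity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ends}]
The graph $X$ is unbounded by Proposition~\ref{prop:progress}. Given $R$, we show
that any two vertices $y,y'$ far enough from $o$ can be joined outside the $R$-ball
about $o$.

Choose $g\in G$ with $go$ uniformly close to $y$. By Proposition~\ref{prop:shadow}(2),
any $\zeta\in\Omega(g)$ has $(\zeta|y)_o\geq d(o,y)-C$. Choose $\zeta'$ for $y'$ in
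the same way. Subdividing a path from $\zeta$ to $\zeta'$ gives a sequence
$y,\zeta_0,\dots,\zeta_m,y'$ in which consecutive Gromov products exceed $R+2\delta$.
Replace each $\zeta_i$ by a vertex close enough to it in $X\cup\partial X$. By (H1),
consecutive Gromov products still exceed $R$. So geodesics between consecutive
vertices miss the $R$-ball.
\end{proof}

\end{document}
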